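\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\HHH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\oT}{\overline{\mathcal T}}
\newcommand{\oB}{\overline B}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
\newcommand{\QD}{\operatorname{QD}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Mod}{\operatorname{Mod}}
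\newcommand{\pslc}{\operatorname{PSL}_2\mathbb C}

\begin{document}
\title{Topological rigidity of Bers boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed hyperbolic surface of genus at least three is determined by the homeomorphism type of the Bers boundary based at it. In fact, every homeomorphism between two such boundaries is induced by an isometry of the base surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Be}, Bers associated a compactification of Teichm\"uller space to each closed oriented hyperbolic surface $X$ of genus $g$. The quasi-Fuchsian groups with bottom conformal boundary $X$ form a bounded domain $B_X\subset\C^{3g-3}$, the {\bf Bers slice}. Their other algebraic limits form its frontier $\partial_X$, the {\bf Bers boundary}. Any two slices of the same genus are naturally biholomorphic, but Kerckhoff and Thurston \cite{KT} discovered that this map need not extend continuously to the boundaries. Their theorem concerns one particular map, and it leaves the following questions open.

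\begin{qn}\label{mainq}\leavevmode
\begin{enumerate}
\item Does the homeomorphism type of $\partial_X$, or of $\oB_X=B_X\cup\partial_X$, depend on $X$?
\item What are the self-homeomorphisms of $\partial_X$?
\end{enumerate}
\end{qn}

Earlier work points in two directions.

\begin{enumerate}
\item Much of $\partial_X$ is independent of $X$. For the once-punctured torus it is always a circle \cite{Mi1}. In general its points are classified by invariants which do not involve $X$ \cite{BCM}, and these invariants determine the identifications made by the Cannon-Thurston maps \cite{Mj}. The points without parabolics form a copy of the space of ending laminations \cite{LS}. Ohshika \cite{Oh2} collapsed each quasi-conformal deformation space in $\partial_X$ to a point. He showed that the resulting non-Hausdorff space is independent of $X$, and that its self-homeomorphisms are those induced by extended mapping classes.
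\item On the other hand, algebraic limits are approached in complicated ways. Limit sets can move discontinuously \cite{MS2}, and Mj and Ohshika \cite{MO} showed that whether they do so depends on the twisting about cusps along the sequence. Twisting is also the reason why spaces of Kleinian surface groups are not locally connected \cite{Bm,Mag}. Bromberg conjectured a similar failure for Bers slices \cite[Conjecture 5.2]{Bm}.
\end{enumerate}

We shall answer Question \ref{mainq} in every genus $g\ge3$, by showing that twisting about cusps records the whole geometry of $X$ in the topology of $\partial_X$. An isometry $f\colon X\to X'$ {\bf induces} a homeomorphism $\partial_X\to\partial_{X'}$. It sends a representation $\rho$ to $\rho\circ f_*^{-1}$, followed by complex conjugation if $f$ reverses orientation. Our main theorem says that there are no other homeomorphisms.

\begin{theorem}\label{main}
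Let $X$ and $X'$ be closed oriented hyperbolic surfaces, with $X$ of genus at least $3$. Then every homeomorphism $\partial_X\to\partial_{X'}$ is induced by a unique isometry $X\to X'$.
\end{theorem}

\begin{cor}\label{maincor}
For $X$ and $X'$ as above, the following are equivalent:
\begin{enumerate}
\item the Bers compactifications $\oB_X$ and $\oB_{X'}$ are homeomorphic;
\item the Bers boundaries $\partial_X$ and $\partial_{X'}$ are homeomorphic;
\item $X$ and $X'$ are isometric.
\end{enumerate}
Moreover, the homeomorphism group of $\partial_X$ is the finite group of isometries of $X$.
\end{cor}

\begin{rmk}
The homeomorphism in Theorem \ref{main} is not assumed to respect markings, cusps or end invariants, nor to extend to the slices. Thus each genus $g\ge3$ gives a continuum of topologically distinct Bers compactifications, and for generic $X$ the identity is the only self-homeomorphism of $\partial_X$. We do not settle the case of genus two, where the argument of \S\ref{sec:conn} is unavailable.
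\end{rmk}

To prove Theorem \ref{main} we have to recognise cusps topologically. A space is {\bf weakly locally connected} at $x$ if, for every neighbourhood $V$ of $x$, the component of $V$ containing $x$ is again a neighbourhood of $x$. For a simple closed curve $\gamma$, let $T_\gamma\subset\partial_X$ be the set of geometrically finite groups whose only parabolic curve is $\gamma$. We call $T_\gamma$ a {\bf stratum}. It would not be enough for us to find some points where local connectivity fails, or even a dense set of them. We need the following.

\begin{theorem}\label{local}
Let $X$ have genus at least $3$.
\begin{enumerate}
\item $\partial_X$ is weakly locally connected at every point without parabolics.
\item Every stratum $T_\gamma$ has a connected, open and dense subset at no point of which $\partial_X$ is weakly locally connected.
\end{enumerate}
\end{theorem}

Part (1) is the analogue for $\partial_X$ of a theorem of Brock, Bromberg, Canary and Minsky \cite{BBCM}. The sequences responsible for part (2) are iterated Dehn twists as in \cite{KT}. Along them the Cannon-Thurston maps converge pointwise \cite{MS1,MO}, yet the groups cannot be joined to their limit by short paths in $\oB_X$.

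Several ideas in the proofs have earlier sources. It is due to Bromberg \cite{Bm} that a bounded component in the space of cusp shapes obstructs local connectivity. We produce such components from Goodman's spirals \cite{Go} in the Maskit slice. The passage from a boundary homeomorphism to Ivanov's theorem follows \cite{Oh2}, and Lemma \ref{skin} adapts an argument of Dumas and Kent \cite{DK}.

\section{Preliminaries}

\subsection{Bers slices}\label{sec:basic}
Let $S$ be a closed oriented surface of genus $g\ge3$, and put $d=3g-3$. A {\bf curve} is an isotopy class of essential non-peripheral simple closed curves. We use the same letter for a corresponding element of the fundamental group. The Dehn twist about $\gamma$ is $D_\gamma$, and $D_c=\prod_{\gamma\in c}D_\gamma$ for a multicurve $c$.

Let $F$ be $S$ or a connected essential subsurface of negative Euler characteristic. We write $\XX(F)$ for the $\pslc$-character variety of $\pi_1(F)$, and $AH(F)$ for the closed subset of discrete faithful representations. {\it No condition is imposed on peripheral elements.} Mapping classes act on $\XX(F)$ as in the introduction. We put $t_a(\rho)=\tr^2\rho(a)-4$. Thus $\rho(a)$ is elliptic if $t_a(\rho)\in(-4,0)$, and then $\rho\notin AH(F)$.

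Let $\T(F)$ be the Teichm\"uller space of finite-area structures on the interior of $F$. We say that $\rho$ {\bf has top} $y\in\T(F)$ if a univalent map of the upper half-plane conjugates the Fuchsian representation of $y$ to $\rho$. The following facts are classical \cite{Be,Ma1}. The point $y$ and the univalent map are determined by $\rho$. The representations with top in a given compact set form a compact subset of $AH(F)$. If $\rho$ has top $y$, then $\rho(a)$ has a complex length of modulus at most twice the length of $a$ on $y$ (Bers' inequality).

The projective structures on $y$ with parabolic ends are parametrised by the space $\QD(y)$ of integrable holomorphic quadratic differentials. The holonomy map is injective on $\QD(y)$ \cite{Kr}. As $y$ varies, it is a local biholomorphism to the variety of characters with parabolic peripheral elements \cite{He,Lu}.

Put $\T=\T(S)$ and $\T_c=\T(S\setminus c)$. The augmented Teichm\"uller space $\oT$ is the union of $\T$ and all the $\T_c$. It is the Weil-Petersson completion of $\T$ \cite{Ms}, and $\oT/\Mod(S)$ is compact. We regard a pants decomposition $\PP$ as the only point of $\T_\PP$. If $X,Y\in\oT$ have no node in common, there is a unique geometrically finite $Q(X,Y)\in AH(S)$ with bottom and top conformal boundaries $X$ and $Y$. Its parabolic curves are the nodes. The map $Q$ is continuous and equivariant \cite{Ab,Oh1,AL}. On each $\T_c$ it is holomorphic in $Y$ and anti-holomorphic in $X$.

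From now on $X\in\T$. We have $B_X=Q(X,\T)$, and we identify $\oB_X$ with a compact subset of $\QD(\bar X)\cong\C^d$, which carries the $L^1$-norm. Put
\[
T_c=Q(X,\T_c),\qquad P_\gamma=\{x\in\partial_X: t_\gamma(x)=0\}.
\]
The parabolic elements of $x\in\partial_X$ are the conjugates of the non-zero powers of the curves of a multicurve \cite{Ma1}. If this is a pants decomposition $\PP$, then $x$ is the {\bf maximal cusp} $Q(X,\PP)$. Maximal cusps are dense in $\partial_X$ \cite{Mc}. Note that $\overline{T_a}$ meets $\overline{T_b}$ if and only if $i(a,b)=0$.

\subsection{Parabolic loci}

\begin{lemma}\label{coord}
If the curves of $c$ are parabolic at $x\in\partial_X$, then the functions $t_\gamma$, $\gamma\in c$, have linearly independent differentials on $\QD(\bar X)$ at $x$.
\end{lemma}

\begin{proof}
Extend $c$ to a pants decomposition. The restriction of $x$ to each pair of pants is irreducible, so it can be deformed holomorphically with the three boundary traces as free parameters. Nearby non-central matrices with equal traces are conjugate by a matrix which depends holomorphically on them. Hence these deformations can be glued, and the differentials are independent on $\XX(S)$. They are therefore independent on the space of all projective structures.

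Now deform $x$ quasi-conformally, using Beltrami differentials supported on its invariant component. This gives a local holomorphic section of the bundle of projective structures over Teichm\"uller space, and all the $t_\gamma$, $\gamma\in c$, vanish on it. So their differentials are independent on the fibre.
\end{proof}

It follows that $P_\gamma$ lies in a complex manifold $H_\gamma$ of dimension $d-1$, namely the part of $\{t_\gamma=0\}$ where the differential of $t_\gamma$ is non-zero. It also follows that the topological dimension satisfies
\begin{equation}\label{dim}
\dim(P_a\cap P_b)\le 2d-4\qquad\text{for } a\ne b .
\end{equation}

\begin{lemma}\label{interior}
The interior of $P_\gamma$ in $H_\gamma$ is $T_\gamma$.
\end{lemma}

\begin{proof}
The set $T_\gamma$ is open in $H_\gamma$ by invariance of domain. Conversely, let $\Delta\subset P_\gamma$ be an open ball of $H_\gamma$. It is a holomorphic family of discrete faithful representations, so its members are quasi-conformally conjugate \cite{Su2}. By \eqref{dim}, their only parabolic curve is $\gamma$. Their top conformal boundary is therefore a union $R$ of components of $S\setminus\gamma$. By Sullivan's rigidity theorem \cite{Su1}, $\Delta$ lies in a holomorphic image of $\T(R)$, whence $\dim_\C\T(R)\ge d-1$. No component of $S\setminus\gamma$ is a pair of pants, so $R=S\setminus\gamma$ and $\Delta\subset T_\gamma$.
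\end{proof}

\subsection{Twisting about a parabolic curve}\label{sec:twist}
Let $\gamma$ be a curve on $F$ which is parabolic for $\sigma\in AH(F)$, and let $\rho\in\XX(F)$ be close to $\sigma$. Then $\rho(\gamma)=\exp\xi$ for a unique $\xi\in\mathfrak{sl}_2\C$ with small eigenvalues, which we denote by $\pm\ell_\gamma(\rho)/2$. The function $\ell_\gamma^2$ is continuous, and $t_\gamma=4\sinh^2(\ell_\gamma/2)$. For $z\in\C$ put $\rho(\gamma)^z=\exp(z\xi)$.

The {\bf twist} $\tw^z_\gamma\rho$ is obtained by cutting along $\gamma$ and regluing with $\rho(\gamma)^z$. Let $J$ and $J'$ be the stabilisers of the two complementary regions adjacent to the axis of $\gamma$ in the universal cover. Then $\tw^z_\gamma\rho$ has a representative equal to $\rho$ on $J$ and to $\rho(\gamma)^z\rho(\cdot)\rho(\gamma)^{-z}$ on $J'$. The twist is continuous in $(\rho,z)$. We fix signs so that $\tw^n_\gamma\rho=D_\gamma^{-n}\rho$ for integers $n$. We shall repeatedly use the following observation, in which $n$ and $j\ne0$ are integers:
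\begin{equation}\label{key}
\text{if}\quad \ell_\gamma(\rho)=\pm\frac{2\pi i j}{n-z},\quad\text{then}\quad \tw^z_\gamma\rho=D_\gamma^{-n}\rho .
\end{equation}
Indeed, in this case $\exp((n-z)\xi)=1$ in $\pslc$.

Twists about disjoint curves commute, so $\tw_c^z\sigma$ is defined for a parabolic multicurve $c$ and $z\in\C^c$. We then take $J,J'$ to be stabilisers of regions complementary to $c$. The groups $\sigma(J)$ and $\sigma(J')$ have trivial centralisers. Hence {\it $z_\gamma$ is determined by the restriction of $\tw^z_c\sigma$ to $\langle J,J'\rangle$}.

\begin{lemma}\label{degree}
Let $\gamma$ be parabolic for $\sigma\in AH(S)$, and let $a$ be a curve crossing $\gamma$. Then $z\mapsto t_a(\tw^z_\gamma\sigma)$ is a polynomial of degree exactly $2i(a,\gamma)$.
\end{lemma}

\begin{proof}
Let $m=i(a,\gamma)$. The axis of $a$ successively crosses the axes of conjugates $\gamma_1,\dots,\gamma_m,\gamma_{m+1}=a\gamma_1a^{-1}$ of $\gamma^{\pm1}$. Write $\sigma(\gamma_k)=1+\xi_k$, with $\xi_k$ nilpotent of rank one. The twisted image of $a$ is $(1+z\xi_1)\cdots(1+z\xi_m)\sigma(a)$. The coefficient of $z^m$ in its trace is $\tr(\xi_1\cdots\xi_m\sigma(a))$. This vanishes only if some $\sigma(\gamma_k)$ and $\sigma(\gamma_{k+1})$ have the same fixed point. They would then commute, contrary to faithfulness.
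\end{proof}

\begin{lemma}\label{powers}
Let $c$ be a multicurve on $F$, and let $D_k=\prod_{\gamma\in c}D_\gamma^{n_k(\gamma)}$ with all $|n_k(\gamma)|\to\infty$. Suppose that $\rho_k\to\sigma$ and $D_k^{-1}\rho_k\to\nu$ in $AH(F)$. Then $c$ is parabolic for $\sigma$, and $\nu=\tw^w_c\sigma$ for some $w\in\C^c$. For each $\gamma\in c$ and all large $k$,
\[
\ell_\gamma(\rho_k)=\frac{2\pi i j_k}{n_k(\gamma)-w_k},
\]
where $j_k$ is a non-zero integer and $w_k\to w_\gamma$.
\end{lemma}

\begin{proof}
Choose convergent representatives, fix $\gamma$, and put $n_k=n_k(\gamma)$ and $g_k=\rho_k(\gamma)^{n_k}$. A representative of $D_k^{-1}\rho_k$ equals $\rho_k$ on $J$ and $g_k\rho_kg_k^{-1}$ on $J'$. Conjugation acts properly on non-elementary representations. Applied to $J$, this shows that these representatives are bounded. Applied to $J'$, it then shows that $(g_k)$ is bounded. So $\sigma(\gamma)$ is not loxodromic, and must be parabolic. Every limit of $(g_k)$ commutes with it, and so has the form $\sigma(\gamma)^{w_\gamma}$. Thus $\nu=\tw^w_c\sigma$. This equation determines $w$, so $(g_k)$ converges.

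Write $\rho_k(\gamma)=\exp\xi_k$, with $\xi_k$ tending to a nilpotent $\xi\ne0$. The exponential map is a local diffeomorphism at $w_\gamma\xi$, so $g_k=\exp\zeta_k$ with $\zeta_k\to w_\gamma\xi$. Since $g_k$ commutes with every $\exp(s\xi_k)$, local injectivity gives $[\xi_k,\zeta_k]=0$. Hence $\zeta_k=w_k\xi_k$ with $w_k\to w_\gamma$. The formula now follows from $\exp((n_k-w_k)\xi_k)=1$.
\end{proof}

\subsection{Limits of iterated Dehn twists}
The following description goes back to Kerckhoff and Thurston \cite{KT}; see also \cite{Br2} and \cite[\S3]{Bm}.

\begin{theorem}\label{filling}\leavevmode
\begin{enumerate}
\item For a multicurve $c$ and $Y\in\T$, the limits
\[
\Phi_c(Y)=\lim_{n\to\infty}Q(X,D_c^nY),\qquad \Psi_c(Y)=\lim_{n\to\infty}Q(D_c^{-n}X,Y)
\]
exist. They have the form $Q(X,Z)$ and $Q(A,Y)$ with $Z,A\in\T_c$, and $\Psi_c(Y)=\tw_c^{w(Y)}\Phi_c(Y)$ for a holomorphic map $w\colon\T\to\C^c$. The map $\Phi_c\colon\T\to T_c$ is a surjective holomorphic submersion.
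\item Let $\gamma$ and $a$ be distinct curves, neither of which is a node of $Y\in\oT$. Then the double sequence $Q(X,D_\gamma^mD_a^nY)$ converges as $m,n\to\infty$.
\end{enumerate}
\end{theorem}

We recall how this follows from hyperbolic Dehn filling. Give the complement of $c\times\{1/2\}$ in $S\times[0,1]$ its geometrically finite structure with conformal boundary $(X,Y)$. Filling the cusps along the slopes $1/n$ gives $Q(X,D_c^nY)$. By the filling theorem \cite{Bm,FPS}, which allows rank-one cusps, fillings with fixed conformal boundary converge to the unfilled manifold as all the slopes become long, and so do their holonomies. Thus $\Phi_c(Y)$ and $\Psi_c(Y)$ are the bottom and top surface subgroups, and $w(Y)$ lists the shapes of the cusps. These depend holomorphically on $Y$.

The pair $(\Phi_c,w)$ determines $\Psi_c$, and hence $Y$. It is thus an injective holomorphic map between manifolds of dimension $d$, so $\Phi_c$ is a submersion. Given $\sigma\in T_c$, adjoin to it elements $\sigma(\gamma)^{w_\gamma}$ with $|\operatorname{Im}w_\gamma|$ large. By Maskit's combination theorem \cite{Ma2} this yields one of the unfilled manifolds above, so $\Phi_c$ is surjective. For (2), apply the filling theorem to the complement of $\gamma\times\{1/3\}$ and $a\times\{2/3\}$.

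\subsection{Ending laminations}
Let $\CC$ be the curve graph of $S$, which is Gromov hyperbolic \cite{MM}. When a point of $\T$ appears as an argument of the distance $d_\CC$, it stands for one of its shortest curves. This assignment is coarsely Lipschitz for the Weil-Petersson metric \cite{Br3}. The boundary of $\CC$ is the space of ending laminations, and curves $\gamma_k$ tend to $\lambda\in\partial\CC$ if and only if all their projective limits are supported on $\lambda$ \cite{Kl}.

Translation length extends to a continuous function of a point of $AH(S)$ and a measured lamination \cite{Br1}. In a geometrically finite group it vanishes only on laminations supported on parabolic curves. By \cite{Bo,BCM}, the points of $\partial_X$ without parabolics are indexed as $x_\lambda$, $\lambda\in\partial\CC$. The laminations of length zero at $x_\lambda$ are those supported on $\lambda$, and these have positive length at every other point of $\oB_X$.

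\begin{lemma}\label{ends}\leavevmode
\begin{enumerate}
\item Let $x_k\in P_{\gamma_k}$. Then $x_k\to x_\lambda$ if and only if $\gamma_k\to\lambda$.
\item If $Y_k\in\T$ and $Q(X,Y_k)\to x_\lambda$, then $d_\CC(X,Y_k)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Along any subsequence on which both converge, the projective limit of $\gamma_k$ has length zero at the limit of $x_k$. Both implications follow from the facts above.

(2) We may pass to subsequences. Take pants decompositions $\PP_k$ of bounded length on $Y_k$. If infinitely many are distinct, choose distinct curves $\gamma_k\in\PP_k$. By Bers' inequality their projective limits have length zero at $x_\lambda$. So $\gamma_k\to\lambda$, which gives the conclusion.

Otherwise we may assume that $\PP_k$ is constant. Its curves have lengths bounded below on $Y_k$, since $x_\lambda$ has no parabolics. Hence $Y_k=D_kY_k'$, where $(Y'_k)$ is bounded and the $D_k$ are unbounded multi-twists. The representations $D_k^{-1}Q(X,Y_k)$ have top $Y_k'$, so they are bounded. Lemma \ref{powers} then gives a parabolic in $x_\lambda$, a contradiction.
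\end{proof}

\subsection{Spirals in the Maskit slice}
A {\bf handle} is an essential one-holed torus $W\subset S$. Let $a$ be a curve in $W$, and complete it to a basis $a,a'$ of $\pi_1(W)$. Every point of $AH(W)$ at which $a$ and $\partial W$ are parabolic belongs to the family
\[
\mu_u(a)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\mu_u(a')=\begin{pmatrix}2iu&i/2\\2i&0\end{pmatrix}\qquad(u\in\C).
\]
We orient the basis so that $\tw_a^z\mu_u=\mu_{u+z}$. For each $y\in\T(W)$, exactly one $\mu_u$ has top $y$. These values of $u$ form the {\bf Maskit slice} $\MM$, whose closure $\overline\MM$ in $\C$ is disjoint from the real axis.

\begin{theorem}\label{spiral}\leavevmode
\begin{enumerate}
\item {\rm (Minsky \cite{Mi1})} $\MM$ is a Jordan domain in the Riemann sphere, and $\mu_u\in AH(W)$ if and only if $u$ or $\bar u$ lies in $\overline\MM$.
\item {\rm (Goodman \cite{Go})} There is a point $u_*\in\Fr\MM$ about which the boundary spirals infinitely: a continuous branch of $\arg(u-u_*)$ is unbounded along a path in $\overline\MM\setminus\{u_*\}$ tending to $u_*$.
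\end{enumerate}
\end{theorem}

\begin{cor}\label{extspiral}
There is a path $\Gamma$ tending to $u_*$ along which $\mu_u\notin AH(W)$ and $\arg(u-u_*)$ is unbounded.
\end{cor}

\begin{proof}
By (1) there is a path tending to $u_*$ with the first property. If its argument were bounded, its lifts under $\log(u-u_*)$ would cut a left half-plane into pieces of bounded height. One of these would contain a lift of the tail of the path in (2), which is impossible.
\end{proof}

\subsection{Statements and scheme}
Let $X'$ be a second point of $\T$. We mark the objects associated with $X'$ by primes. Theorem \ref{main} splits into two statements.

\begin{theorem}\label{strata}
For every homeomorphism $h\colon\partial_X\to\partial_{X'}$ there is a unique extended mapping class $f$ such that $h(T_\gamma)=T'_{f\gamma}$ for all curves $\gamma$.
\end{theorem}

\begin{theorem}\label{base}
If a homeomorphism $h\colon\partial_X\to\partial_{X'}$ satisfies $h(T_\gamma)=T'_\gamma$ for all curves $\gamma$, then $X=X'$ and $h$ is the identity.
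\end{theorem}

The proofs are arranged as follows.
\begin{enumerate}
\item In Section \ref{sec:far} we show that the maps $\Phi_c$ are controlled by their values at pants decompositions. Both theorems rely on this.
\item In Section \ref{sec:fail} we prove Theorem \ref{local} (2).
\item In Section \ref{sec:strata} we prove Theorem \ref{local} (1) and deduce Theorem \ref{strata}.
\item In Section \ref{sec:base} we prove Theorem \ref{base}, and then Theorem \ref{main} and Corollary \ref{maincor}.
\end{enumerate}

\section{Far from the base point}\label{sec:far}

\subsection{Decay of the derivative}
The next estimate is in the spirit of \cite{Mc} and of the inflexibility theorems of \cite{BB}. Its proof borrows the flux argument used for the Ahlfors measure conjecture by Thurston and Canary \cite{Ca}. We need two facts about a manifold $N$ in $AH(S)$, for a sufficiently large constant $L$.
\begin{enumerate}
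\item[(a)] The curves of length at most $L$ in $N$ form a quasi-convex subset of $\CC$ \cite[Theorem 3.1]{Mi2}.
\item[(b)] If two curves are represented by loops of length at most $L$ lying within distance $2$ of each other in $N$, then their distance in $\CC$ is bounded \cite[\S7]{BB}.
\end{enumerate}
In both statements the constants depend only on $L$ and $S$.

\begin{prop}\label{decay}
The derivative of $Y\mapsto Q(X,Y)\in\QD(\bar X)$, measured from the Weil-Petersson norm to the $L^1$-norm, is bounded on $\T$ and tends to $0$ as $d_\CC(X,Y)\to\infty$.
\end{prop}

\begin{proof}
Let $N$ be the manifold of $Q(X,Y)$. Let $\Omega^-$ and $\Omega^+$ be the components of the domain of discontinuity covering $X$ and $Y$, with $\infty$ in the limit set. For $\zeta\in\Omega^+$ put
\[
k(\zeta)=\int_{\Omega^-}\frac{|dz|^2}{|\zeta-z|^4}.
\]
The form $k\,|d\zeta|^2$ descends to $Y$. Let $I$ be its integral. We have $k(\zeta)\le\pi/\operatorname{dist}(\zeta,\Omega^-)^2$, so by Koebe's theorem this form is at most $4\pi$ times the hyperbolic area form. In particular $I$ is bounded.

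The derivative in the direction of a Beltrami differential $\mu$ on $Y$ is the quadratic differential $-\frac6\pi\int_{\Omega^+}\mu(\zeta)(\zeta-z)^{-4}|d\zeta|^2$ on $\Omega^-$. By Fubini's theorem and the Cauchy-Schwarz inequality, its $L^1$-norm on $X$ is at most
\[
\frac6\pi\int_Y|\mu|\,k\,|d\zeta|^2\le\frac6\pi\,(4\pi I)^{1/2}\,\|\mu\|_{L^2(Y)}.
\]
It remains to show that $I\to0$ as $d_\CC(X,Y)\to\infty$.

\smallskip
\noindent{\bf $I$ as a flux:} Let $v$ be the harmonic function on $N$ given by the visual measure of $\Omega^-$. In upper half-space coordinates,
\[
v(\zeta,r)=\frac{r^2}{\pi}\int_{\Omega^-}\frac{|dz|^2}{(|\zeta-z|^2+r^2)^2}.
\]
This formula, and the corresponding one for $1-v$, show that the closed form $*dv$ extends smoothly to the conformal boundary. Its restriction to $Y$ is $\pm\frac2\pi k\,|d\zeta|^2$. So the flux of $\nabla v$ through any surface homotopic to a level surface has absolute value $E=2I/\pi$. Stokes' theorem for $v\,{*dv}$ gives $\int_N|\nabla v|^2=E$.

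\smallskip
\noindent{\bf Estimating the flux:} Fix an integer $n$ and a small $\epsilon>0$. The shortest curves of $X$ and $Y$ have bounded length in $N$. If $d_\CC(X,Y)$ is large, then by (a) there are $n$ curves of bounded length in $N$ which are pairwise far apart in $\CC$. Realise each by a pleated surface. Through every point of such a surface passes an essential simple loop of bounded length, and this loop is at bounded distance in $\CC$ from the realised curve. By (b), the $1$-neighbourhoods of the $n$ surfaces are disjoint. Choose one of the surfaces for which the integral of $|\nabla v|^2$ over this neighbourhood is at most $E/n$.

The $\epsilon$-thin part of this surface has area $O(\epsilon)$, and $|\nabla v|\le2$ everywhere. Through each point of the $\epsilon$-thick part pass two non-commuting loops whose lengths are bounded in terms of $\epsilon$. By the Margulis lemma, the injectivity radius of $N$ at the image point is bounded below in terms of $\epsilon$. The interior estimate for harmonic functions then gives $|\nabla v|\le C(\epsilon)(E/n)^{1/2}$ there. Integrating over the surface, we get
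\[
E\le O(\epsilon)+C'(\epsilon)(E/n)^{1/2}.
\]
Since $E$ is bounded, the right side is arbitrarily small if we choose first $\epsilon$ and then $n$.
\end{proof}

\begin{cor}\label{approx}
The limit $\Phi_c(Y)=\lim_nQ(X,D_c^nY)$ exists for all $Y\in\oT$ and is continuous on $\oT$. If $Y_k\in\T$ satisfy $d_\CC(X,Y_k)\to\infty$, and $\PP_k$ is a pants decomposition at bounded Weil-Petersson distance from $Y_k$, then $\|\Phi_c(Y_k)-\Phi_c(\PP_k)\|\to0$.
\end{cor}

\begin{proof}
The maps $Y\mapsto Q(X,D_c^nY)$ are uniformly Lipschitz and converge on the dense subset $\T$. This proves the first statement. The twist $D_c$ preserves the distance in $\CC$ from a curve of $c$. Hence, along a path of bounded length from $Y_k$ to $\PP_k$, the derivatives of these maps tend to $0$ as $k\to\infty$, uniformly in $n$.
\end{proof}

\subsection{A maximum principle}
Cusps are negligible for boundary values of holomorphic maps into a Bers slice, as Shiga observed for discs \cite{Sh}. We use this in the following form.

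\begin{lemma}\label{max}
Let $M\subset\T$ be a non-empty complex submanifold of positive dimension which is closed as a subset. If a bounded holomorphic map $\varphi\colon M\to\C^m$ tends to $0$ as $d_\CC(X,Y)\to\infty$ in $M$, then $\varphi=0$. In particular, taking $\varphi=1$, the function $d_\CC(X,\cdot)$ is unbounded on $M$.
\end{lemma}

\begin{proof}
Identify $\T$ with $B_X$ and fix $Y_0\in M$. Choose constants $m_\gamma\ge\max_{\oB_X}|t_\gamma|$, and $\epsilon_\gamma>0$ so small that
\[
v=\sum_\gamma\epsilon_\gamma\log(|t_\gamma|/m_\gamma)
\]
is finite at $Y_0$. The function $v\le0$ is plurisubharmonic on $B_X$, and it tends to $-\infty$ at every point of every $P_\gamma$. At the other boundary points of $M$ we have $\varphi\to0$, by Lemma \ref{ends} (2). So for each $\delta>0$, the plurisubharmonic function $|\varphi|+\delta v$ has upper limit at most $0$ along every sequence leaving the compact subsets of $M$. Since $M$ has no compact component, the maximum principle gives $|\varphi(Y_0)|\le-\delta v(Y_0)$. Now let $\delta\to0$.
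\end{proof}

By Theorem \ref{filling}, the lemma applies to every fibre of $\Phi_c\colon\T\to T_c$.

\section{Failure of local connectivity}\label{sec:fail}

In this section we prove Theorem \ref{local} (2). We fix the curve $\gamma$, and write $\Phi=\Phi_\gamma$ and $\Psi=\Psi_\gamma$.

\smallskip
\noindent{\bf Idea of proof:} Local connectivity fails at $\Phi(Y)$ as soon as $\Psi(Y)$ is encircled, in its plane of twists about $\gamma$, by representations outside $AH(S)$. We make such a loop out of two pieces. One is a spiral in the complement of the Maskit slice of a handle $W$. The other is a nearly radial arc on which $\partial W$ is elliptic. This puts a condition on $Y$ only inside $W$. The conditions for two disjoint handles can therefore be met simultaneously, and passing from handle to handle we obtain a large connected set.

\subsection{Fences}

\begin{definition}
Let $\gamma$ be parabolic for $\nu\in AH(S)$. We say that $\nu$ is {\bf fenced} if there is a loop in $\C\setminus\{0\}$, with non-zero winding number about $0$, along which $\tw^z_\gamma\nu\notin AH(S)$. We put $\OO=\{Y\in\T:\Psi(Y)\text{ is fenced}\}$.
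\end{definition}

Since $AH(S)$ is closed, being fenced is an open condition. In particular $\OO$ is open.

\begin{lemma}\label{fence}
If $Y\in\OO$, then $\partial_X$ is not weakly locally connected at $\Phi(Y)$.
\end{lemma}

\begin{proof}
Put $\sigma=\Phi(Y)$, $w=w(Y)$ and $\rho_n=Q(X,D_\gamma^nY)$. Since $\tw^w_\gamma\sigma$ is fenced, there is a bounded open set $U\ni w$ such that $\tw^z_\gamma\sigma\notin AH(S)$ for all $z\in\Fr U$. The same holds with $\sigma$ replaced by any $\rho$ in a small ball $V\subset\QD(\bar X)$ about $\sigma$.

By Lemma \ref{powers}, $\ell_\gamma(\rho_n)=2\pi ij_n/(n-w_n)$ with $w_n\to w$. For large $n$, the function $\psi_n(z)=(2\pi ij_n/(n-z))^2$ is holomorphic and nowhere zero near $\overline U$. Let $\rho\in V\cap\oB_X$. Then $D_\gamma^{-n}\rho\in AH(S)$, so \eqref{key} shows that $\ell_\gamma(\rho)^2\notin\psi_n(\Fr U)$. Consequently the set
\[
A_n=\{\rho\in V\cap\oB_X:\ \ell_\gamma(\rho)^2\in\psi_n(U)\}
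\]
is both open and closed in $V\cap\oB_X$. For large $n$ it contains $\rho_n$ but not $\sigma$.

Let $x_n$ be the first point of $\partial_X$ on the segment from $\rho_n$ to $\sigma$. Then $x_n\in A_n$ and $x_n\to\sigma$. So the component of $V\cap\partial_X$ containing $\sigma$ is not a neighbourhood of $\sigma$.
\end{proof}

\subsection{Fences from a handle}
We have no control over the critical points of trace functions. The next lemma deals with this by using spirals at many scales.

\begin{lemma}\label{poly}
Let $N\ge2$, and let $\Gamma_1,\dots,\Gamma_N$ be compact paths in $\C\setminus\{0\}$. Let $r_j$ and $R_j$ be the least and greatest modulus on $\Gamma_j$. Suppose that $r_j>4(4N)^{2N}R_{j+1}$ for $j<N$, and that the total change of argument along each $\Gamma_j$ exceeds $8\pi N$ in absolute value. Let $p$ and $q$ be non-constant polynomials vanishing at $0$, with $\deg pq\le N$. Then
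\[
p^{-1}(\Gamma_1\cup\dots\cup\Gamma_N)\ \cup\ q^{-1}\big((-\infty,0)\big)
\]
contains a loop with non-zero winding number about $0$. This loop lies in a disc centred at $0$ on which $|p|\le4R_1$.
\end{lemma}

\begin{proof}
Write $p(z)=C\prod(z-z_i)$, and put $m(s)=|C|\prod\max(s,|z_i|)$ and $\lambda=4N$. Then $m$ is an increasing homeomorphism of $(0,\infty)$, and $m(\lambda^2s)\le\lambda^{2N}m(s)$. Define $s_j<s_j'$ by $m(s_j)=r_j/2$ and $m(s'_j)=2R_j$. By hypothesis, the $N$ intervals $[s_j/\lambda,\lambda s_j']$ are disjoint. Since $pq$ has fewer than $N$ non-zero roots, we can choose $j$ such that the $j$-th interval contains the modulus of no root.

Let $A=\{s_j\le|z|\le s'_j\}$, and let $k\in\{1,\dots,N\}$ be the number of roots of $p$ which $A$ surrounds. On $A$, the polynomial $p$ is a constant multiple of $z^k$ times at most $N$ factors $1-z_i/z$ or $1-z/z_i$. Each factor is within $1/\lambda$ of $1$. Therefore, on $A$,
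\[
\tfrac12m(|z|)<|p(z)|<2m(|z|),\qquad |zp'(z)/p(z)-k|<\tfrac12,
\]
and $\arg(p(z)/z^k)$ varies by less than $1$. The last two statements also hold for $q$, with its own exponent $k'\ge1$.

We have $|p|<r_j$ on the inner circle of $A$, and $R_j<|p|<4R_j$ on the outer circle. Moreover $p$ has no critical point in $A$. By the argument principle, $p|_A$ is a covering of degree $k$ over $\{r_j\le|u|\le R_j\}$. So $\Gamma_j$ lifts to a path $\alpha$ in $A$, along which $\arg z$ changes by more than $(8\pi N-1)/N>7\pi$.

The argument of $q$ has positive derivative along each circle $|z|=s$ in $A$. Hence $q^{-1}((-\infty,0))$ contains an arc $\beta$ joining the two boundary circles of $A$, and $\arg z$ varies by less than $1$ along $\beta$. In the universal cover of $A$, a lift of $\alpha$ must cross two distinct lifts of $\beta$. So $\alpha\cup\beta$ contains the required loop. Finally, $|p|\le4R_1$ on $\{|z|\le s_j'\}$ by the maximum principle.
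\end{proof}

Let $W$ be a handle, $a$ a curve in $W$, and $y\in\T(W)$. Let $O(W,y,\epsilon)$ be the set of $Y\in\T$ on which $\partial W$ has length less than $\epsilon$, and whose Fenchel-Nielsen coordinates at $a$ are within $\epsilon$ of those of $y$. This set is connected, and it is defined by a condition on the hyperbolic structure of $W$ alone. In particular, {\it two such sets belonging to disjoint handles always intersect}. The closure of $O(W,y,\epsilon)$ in $\oT$ contains every noded surface in which $\partial W$ is a node and $W$ carries the structure $y$.

\begin{prop}\label{handle}
Suppose that both $a$ and $b=\partial W$ cross $\gamma$. Then there is $y_0\in\T(W)$ such that, for every sufficiently large $n$, some $O(W,D_a^ny_0,\epsilon)$ is contained in $\OO$.
\end{prop}

\begin{proof}
{\bf A compact set of representations:} Let $\LL$ be the set of all $\nu=\tw^w_\gamma\sigma$, with $\sigma\in P_\gamma$ and $w\in\C$, such that $\nu\in AH(S)$ and $|t_b(\nu)|\le1$. By Lemma \ref{degree}, $t_b(\nu)$ is a polynomial in $w$ of fixed positive degree. Its coefficients are continuous on the compact set $P_\gamma$, and the leading one never vanishes. So $w$ is bounded, and $\LL$ is compact.

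\smallskip
\noindent{\bf Choosing $y_0$:} Put $N=2i(a,\gamma)+2i(b,\gamma)$. By Corollary \ref{extspiral}, we can successively choose subpaths $\Gamma_1,\dots,\Gamma_N$ of $\Gamma$ such that the paths $\Gamma_j-u_*$ satisfy the hypotheses of Lemma \ref{poly}. These hypotheses are open, so they also hold for the paths $\Gamma_j-u_0$, for some $u_0\in\MM$ near $u_*$. Let $y_0$ be the top of $\mu_{u_0}$.

\smallskip
\noindent{\bf Building the fence:} We claim that, for all large $n$, every $\nu\in\LL$ whose restriction to $W$ has top $D_a^ny_0$ is fenced. Suppose not, and take counterexamples $\nu_k\to\nu_\infty\in\LL$ with exponents $n_k\to\infty$. Put $\rho_k=\nu_k|_W$ and $\sigma=\nu_\infty|_W$. The representations $D_a^{-n_k}\rho_k$ have top $y_0$, so we may assume that they converge. By Lemma \ref{powers}, the curve $a$ is parabolic in the limit, which is therefore $\mu_{u_0}$. The same lemma gives
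\[
\mu_{u_0}=\tw_a^w\sigma,\qquad \ell_a(\rho_k)=\frac{2\pi ij_k}{n_k-w_k},\qquad w_k\to w,
\]
and $j_k/n_k\to0$ because $\ell_a(\rho_k)\to0$. Put
\[
\tau_k(x)=4\sinh^2\frac{\pi ij_k}{n_k-w_k-x},\qquad \kappa_k=\tau_k'(0).
\]
Then $\tau_k(0)=t_a(\nu_k)$ and $0\ne\kappa_k\to0$. Differentiating shows that $\tau_k'/\kappa_k\to1$, so
\begin{equation}\label{affine}
(\tau_k(x)-\tau_k(0))/\kappa_k\to x\quad\text{locally uniformly on }\C .
\end{equation}

Consider the polynomials
\[
p_k(z)=\big(t_a(\tw^z_\gamma\nu_k)-t_a(\nu_k)\big)/\kappa_k,\qquad q_k(z)=t_b(\tw^z_\gamma\nu_k).
\]
Both vanish at $0$, the second because $b$ is parabolic for $\rho_k$. By Lemma \ref{degree} they are non-constant and $\deg p_kq_k=N$. Apply Lemma \ref{poly} to them and to the paths $\Gamma_j-u_0$. We get a loop $L_k$ about $0$, lying in a disc centred at $0$ on which $|p_k|$ is bounded independently of $k$. Now $\kappa_k\to0$, while $\kappa_kp_k$ converges to a non-constant polynomial, by Lemma \ref{degree} for $\nu_\infty$. Hence the radii of these discs tend to $0$.

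Since $\nu_k$ is not fenced, there is $z_k\in L_k$ with $\tw^{z_k}_\gamma\nu_k\in AH(S)$. Let $\rho_k'\in AH(W)$ be its restriction to $W$. As $z_k\to0$, we have $\rho_k'\to\sigma$ and $q_k(z_k)\to0$. The element $\rho'_k(b)$ is not elliptic, so $q_k(z_k)$ is not a negative real number when $k$ is large. Thus $u_0+p_k(z_k)$ lies on one of the $\Gamma_j$. After passing to a subsequence, $p_k(z_k)\to x$ with $u_0+x\in\Gamma$. By \eqref{affine} and Hurwitz's theorem, $t_a(\rho_k')=\tau_k(x_k)$ for some $x_k\to x$. In other words, $\ell_a(\rho_k')=\pm2\pi ij_k/(n_k-w_k-x_k)$. By \eqref{key},
\[
D_a^{-n_k}\rho_k'=\tw_a^{w_k+x_k}\rho_k'\ \longrightarrow\ \tw_a^{w+x}\sigma=\mu_{u_0+x}.
\]
The left side lies in the closed set $AH(W)$ and the limit does not. This contradiction proves the claim.

\smallskip
\noindent{\bf Opening the node:} Fix $y=D_a^ny_0$ with $n$ as in the claim. Suppose that there are $Y_k\in O(W,y,1/k)\setminus\OO$. By Bers' inequality $t_b(\Psi(Y_k))\to0$, so we may assume that $\Psi(Y_k)\to\nu\in\LL$. Normalise the Fuchsian representations of the $Y_k$ so that their restrictions to $\pi_1(W)$ converge to that of $y$. The univalent maps conjugating them to $\Psi(Y_k)$ omit the limit sets. In particular they omit three fixed points which converge to distinct points, so they form a normal family. A limit map is $\pi_1(W)$-equivariant. It is not constant, since $\nu(\pi_1(W))$ has no global fixed point, and so it is univalent. Thus $\nu|_W$ has top $y$, and $\nu$ is fenced by the claim. Then so is $\Psi(Y_k)$ for large $k$, a contradiction.
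\end{proof}

\subsection{Connectedness and density}\label{sec:conn}
Take Humphries' generators of $\Mod(S)$. These are the twists about a chain of curves $c_1,\dots,c_{2g}$, and about one more curve which meets only $c_4$. Let $W_0$ and $W_1$ be the handles filled by $c_1\cup c_2$ and by $c_5\cup c_6$. This is where we need $g\ge3$. Every generator except $D_{c_3}$ preserves $W_0$, and $D_{c_3}$ preserves $W_1$. Hence
\begin{equation}\label{disj}
W_1\text{ is disjoint from }W_0\text{ and from }s^{\pm1}W_0\text{ for every generator }s.
\end{equation}
Fix a pants decomposition $\PP_0$ containing $c_1$ and $\partial W_0$. For $f\in\Mod(S)$ put $|f|=d_\CC(\gamma,fc_1)$.

\begin{lemma}\label{oneend}
There is $R$ such that any two elements with $|f|\ge R$ are joined by a path in the Cayley graph of $\Mod(S)$ on which $|f|\ge3$.
\end{lemma}

\begin{proof}
Choose a finite set $K$ of curves which contains $c_1$ and the endpoints of a representative of every orbit of edges of $\CC$. For a curve $b$ put $M_b=\{f:f^{-1}b\in K\}$. Then $M_b$ meets $M_{b'}$ whenever $b$ and $b'$ are adjacent. The set $M_b$ is a finite union of cosets of the stabiliser of $b$, which is finitely generated, and there are finitely many orbits of curves. So there is $C$ such that the $C$-neighbourhood of every $M_b$ in the Cayley graph is connected. On this neighbourhood, $d_\CC(fc_1,b)$ is bounded by a constant $C'$.

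The complement of any ball in $\CC$ is connected, by Rafi and Schleimer \cite[Proposition 4.1]{RS}, whose proof uses Gabai's theorem \cite{Ga}. Put $R=C'+3$. If $|f|,|f'|\ge R$, we can thus join $fc_1$ to $f'c_1$ through curves $b$ with $d_\CC(\gamma,b)\ge R$. The neighbourhoods of the corresponding sets $M_b$ contain the required path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} (2)]
Call a set $O(W,y,\epsilon)$ which is contained in $\OO$ a {\bf patch} of $W$. Suppose that $|f|\ge3$. Then $\gamma$ crosses every curve disjoint from $fc_1$, so both $fW_0$ and $fW_1$ have patches by Proposition \ref{handle}. Every patch of the one meets every patch of the other. Hence all these patches lie in a single component $\OO(f)$ of $\OO$. By \eqref{disj}, $\OO(f)=\OO(fs^{\pm1})$ whenever both are defined. By Lemma \ref{oneend}, there is a component $\OO^*$ such that $\OO(f)=\OO^*$ for all $f$ with $|f|\ge R$.

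Put $G=\Phi(\OO^*)$. It is connected, and it is open in $T_\gamma$ because $\Phi$ is a submersion. By Lemma \ref{fence}, $\partial_X$ is not weakly locally connected at any point of $G$. We must show that $G$ is dense.

We first show that $\Phi(f\PP_0)\in\overline G$ if $|f|\ge R$. Put $\PP=f\PP_0$, $W=fW_0$ and $a=fc_1$, and take $y_0$ from Proposition \ref{handle}. Let $Y_0\in\T_{\PP\setminus a}$ be the noded surface on which $W$ carries the structure $y_0$. For large $n$, the point $D_a^nY_0$ lies in the closure of a patch of $W$. So $\Phi(D_a^nY_0)\in\overline G$, by Corollary \ref{approx}. For fixed $m$, Lemma \ref{powers} applied on $W$ shows that $a$ is parabolic in every limit of $Q(D_\gamma^{-m}X,D_a^nY_0)$ as $n\to\infty$. This limit is therefore the maximal cusp $Q(D_\gamma^{-m}X,\PP)$. By Theorem \ref{filling} (2) we may exchange the two limits:
\[
\lim_n\Phi(D_a^nY_0)=\lim_m\lim_nQ(X,D_\gamma^mD_a^nY_0)=\lim_mQ(X,D_\gamma^m\PP)=\Phi(\PP).
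\]
Thus $\Phi(\PP)\in\overline G$.

Now let $\sigma\in T_\gamma$. By Lemma \ref{max} there are $Y_k\in\T$ with $\Phi(Y_k)=\sigma$ and $d_\CC(X,Y_k)\to\infty$. Choose $f_k$ such that $f_k\PP_0$ is at bounded Weil-Petersson distance from $Y_k$. Then $|f_k|\to\infty$, and $\Phi(f_k\PP_0)\to\sigma$ by Corollary \ref{approx}. Hence $\sigma\in\overline G$.
\end{proof}

\section{Homeomorphisms preserve the strata}\label{sec:strata}

\begin{proof}[Proof of Theorem \ref{local} (1)]
Let $V$ be a closed neighbourhood of $x_\lambda$ in $\partial_X$. By Lemma \ref{ends} (1), there is a neighbourhood $U$ of $\lambda$ in $\CC\cup\partial\CC$ such that $P_\gamma\subset V$ for all $\gamma\in U$. By hyperbolicity, there is a smaller neighbourhood $U'$ such that geodesics between vertices of $U'$ stay in $U$. By Lemma \ref{ends} (1) again, $x_\lambda$ has an open neighbourhood $V'$ which meets $P_\gamma$ only if $\gamma\in U'$.

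Take two maximal cusps in $V'$, and join a parabolic curve of one to a parabolic curve of the other by a geodesic $\gamma_0,\dots,\gamma_m$. The union of the sets $\overline{T_{\gamma_i}}$ is a connected subset of $V$ containing both. So all the maximal cusps in $V'$ lie in one component of $V$. This component is closed and maximal cusps are dense, so it contains $V'$.
\end{proof}

\begin{lemma}\label{cantor}
Let a connected open set $G\subset\mathbb R^n$ be the union of countably many relatively closed sets $F_i$, with $\dim(F_i\cap F_j)\le n-2$ for $i\ne j$. Then some $F_i$ equals $G$.
\end{lemma}

\begin{proof}
The union $Z$ of the sets $F_i\cap F_j$, $i\ne j$, has dimension at most $n-2$ by the countable sum theorem. By Mazurkiewicz's theorem \cite[\S1.8]{En}, any two points of $G\setminus Z$ lie in a continuum contained in $G\setminus Z$. By Sierpi\'nski's theorem, a continuum has no non-trivial partition into countably many closed sets. So $G\setminus Z$ lies in a single $F_i$. Since $G\setminus Z$ is dense, $F_i=G$.
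\end{proof}

\begin{proof}[Proof of Theorem \ref{strata}]
Let $G\subset T_\gamma\cong\mathbb R^{2d-2}$ be given by Theorem \ref{local} (2). The space $\partial_{X'}$ is not weakly locally connected at any point of $h(G)$. By Theorem \ref{local} (1), $G$ is covered by the closed sets $h^{-1}(P'_a)$. By \eqref{dim} and Lemma \ref{cantor}, $h(G)\subset P'_{\gamma'}$ for a single curve $\gamma'$. Since $G$ is dense, $h(T_\gamma)\subset P'_{\gamma'}$. By invariance of domain $h(T_\gamma)$ is open in $H'_{\gamma'}$, so $h(T_\gamma)\subset T'_{\gamma'}$ by Lemma \ref{interior}.

The same argument applies to $h^{-1}$, and distinct strata are disjoint. Hence $h(T_\gamma)=T'_{\gamma'}$, and $\gamma\mapsto\gamma'$ is a bijection. Two curves are disjoint exactly when the closures of their strata meet, so this bijection is an automorphism of $\CC$. By Ivanov's theorem \cite{Iv}, it is induced by an extended mapping class, which is unique since $g\ge3$.
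\end{proof}

\section{Recovering the base point}\label{sec:base}

Let $h$ be as in Theorem \ref{base}. The maximal cusp $Q(X,\PP)$ is the only point of $\bigcap_{\gamma\in\PP}\overline{T_\gamma}$. Therefore
\begin{equation}\label{cusps}
h(Q(X,\PP))=Q(X',\PP)\quad\text{for every pants decomposition }\PP.
\end{equation}
Throughout this section, $c$ is a multicurve with $d-1$ components, and $W$ is the component of $S\setminus c$ which is not a pair of pants. So $W$ is a one-holed torus or a four-holed sphere, and $\T_c=\T(W)$ is a hyperbolic plane.

\subsection{One-dimensional strata}

\begin{lemma}\label{natural}
We have $h\circ\Phi_c=\Phi_c'$ on $\T$, and $h(Q(X,Z))=Q(X',Z)$ for all $Z\in\T_c$.
\end{lemma}

\begin{proof}
Applying \eqref{cusps} to $D_c^n\PP$ and letting $n\to\infty$ gives $h(\Phi_c(\PP))=\Phi'_c(\PP)$ for every $\PP$. Let $\sigma\in T_c$, and let $M\subset\T$ be the fibre of $\Phi_c$ over $\sigma$. Suppose that $Y_k\in M$ and $d_\CC(X,Y_k)\to\infty$. Choose $\PP_k$ at bounded Weil-Petersson distance from $Y_k$. By Corollary \ref{approx}, $\Phi_c(\PP_k)\to\sigma$. Hence $\Phi_c'(\PP_k)\to h(\sigma)$, and the same corollary for $X'$ gives $\Phi'_c(Y_k)\to h(\sigma)$. By Lemma \ref{max}, the bounded holomorphic map $\Phi_c'-h(\sigma)$ vanishes on $M$. This proves the first statement.

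Both $\Phi_c$ and $\Phi_c'$ are surjective holomorphic submersions. It follows that $h$ maps $T_c$ biholomorphically onto $T_c'$. So $h(Q(X,Z))=Q(X',\theta Z)$ for a M\"obius transformation $\theta$ of $\T(W)$.

The circle at infinity of $\T(W)$ is the space of projective measured laminations on $W$. Let $\eta$ be a curve in $W$, and let $Z_s$ be a geodesic ray ending at $\eta$. Then $Z_s\to c\cup\eta$ in $\oT$, so $Q(X',\theta Z_s)\to Q(X',c\cup\eta)$ by \eqref{cusps}. The ray $\theta Z_s$ ends at the lamination $\theta\eta$, whose length on $\theta Z_s$ tends to $0$. By Bers' inequality and the continuity of length, $\theta\eta$ has length zero in $Q(X',c\cup\eta)$. Hence $\theta\eta=\eta$. As this holds for every $\eta$, the map $\theta$ is the identity.
\end{proof}

\subsection{A skinning map}
For $A\in\T_c$ and $Y\in\T$, the restriction $Q(A,Y)|_W$ is quasi-Fuchsian with bottom $A$. We denote its top by $s_Y(A)\in\T(W)$. The map $s_Y$ is anti-holomorphic. Its image is relatively compact, because by the Schwarz lemma no curve of $W$ is longer on $s_Y(A)$ than on $Y$.

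\begin{lemma}\label{skin}
There is $Y\in\T$ for which $s_Y$ is not constant.
\end{lemma}

\begin{proof}
Suppose that every $s_Y$ is constant. Let $\PP$ be a pants decomposition all of whose curves cross $\partial W$. Then $Q(A,\PP)|_W$ is geometrically finite without accidental parabolics, so it is quasi-Fuchsian. Letting $Y\to\PP$, we see that its top $Z$ is independent of $A$. These restrictions therefore form the Bers slice of $W$ with top $Z$.

By Marden's stability theorem \cite{Mar}, the one-dimensional family $\{Q(A,\PP):A\in\T_c\}$ is open in the algebraic subset of $\XX(S)$ where $t_\gamma=0$ for all $\gamma\in c\cup\PP$. So it lies in an algebraic curve. Hence the Bers slice above lies in an algebraic curve in $\XX(W)$, and by analytic continuation so does the whole holonomy image of $\QD(Z)\cong\C$. The holonomy map is injective, so its lift to the smooth projective model of this curve has no essential singularity at $\infty$. It follows that all squared traces are polynomials on $\QD(Z)$.

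This is false. The surface $Z$ is the quotient of the complement of a lattice in $\C$ by a group of maps $z\mapsto\pm z+\omega$, and $\QD(Z)$ is spanned by $dz^2$. We may assume that the group contains the translation by $1$. The projective structures on $Z$ are given by the equations $\varphi''=(V(z)+\lambda)\varphi$, where $V$ is a fixed function of period $1$ and $\lambda\in\C$. Along a horizontal unit segment missing the lattice, the trace of the monodromy of this Hill equation is asymptotic to $e^{\sqrt\lambda}$ as $\lambda\to+\infty$.
\end{proof}

\subsection{Completing the proofs}

\begin{prop}\label{restrict}
For every curve $\eta$ in $W$, the representations $Q(X,c\cup\eta)$ and $Q(X',c\cup\eta)$ have the same restriction to $W$.
\end{prop}

\begin{proof}
Take $Y$ from Lemma \ref{skin}, and put
\[
\sigma_m=\Phi_c(D_\eta^mY),\qquad \nu_m=D_\eta^{-m}\Psi_c(D_\eta^mY)=Q(A_m,Y).
\]
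Define $\sigma_m'$ and $\nu_m'=Q(A_m',Y)$ in the same way from $X'$. Twisting about $c$ does not affect $W$, so $\nu_m|_W=D_\eta^{-m}\sigma_m|_W$, and likewise for $X'$. By Lemma \ref{natural}, $\sigma_m|_W$ and $\sigma'_m|_W$ have the same top. Therefore
\begin{equation}\label{sametop}
s_Y(A_m)=s_Y(A_m').
\end{equation}

The sequences $(\sigma_m)$ and $(\nu_m)$ lie in closures of Bers slices. Apply Lemma \ref{powers} on $W$ to their convergent subsequences. It shows that $\eta$ is parabolic in every limit, so
\[
\sigma_m\to Q(X,c\cup\eta),\qquad \nu_m\to\nu_\infty=Q(c\cup\eta,Y).
\]
The formula in that lemma also shows that the argument of the non-zero number $t_m=t_\eta(\nu_m)$ tends to $\pi$. Similarly $\sigma_m'\to Q(X',c\cup\eta)$ and $\nu_m'\to\nu_\infty$, and the argument of $t_m'=t_\eta(\nu'_m)$ tends to $\pi$.

Apply Lemma \ref{coord} to the Bers slice with top $Y$. It shows that, near $\nu_\infty$, the points of $\QD(Y)$ at which $c$ is parabolic form a holomorphic disc $t\mapsto\nu(t)$, parametrised by $t=t_\eta$. The restriction $\nu_\infty|_W$ has a top, and so is the holonomy of a univalent projective structure on $W$. Since holonomy is a local biholomorphism, this structure extends to a holomorphic family of projective structures with holonomy $\nu(t)|_W$. Let $Z(t)\in\T(W)$ be the underlying Riemann surfaces.

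We claim that $Z(t)=s_Y(A)$ whenever $t$ is small and $\nu(t)=Q(A,Y)$. Indeed, the univalent projective structures on the surfaces $s_Y(A)$ stay in a compact set. As $t\to0$, their only possible limit is the univalent structure with holonomy $\nu_\infty|_W$. So for small $t$ they belong to our family.

In particular $Z(t)$ is not constant, for otherwise $s_Y$ would be constant near $A_m$ for large $m$. In a local coordinate on $\T(W)$ we can thus write $Z(t)=\psi(t)^r$, where $r\ge1$, $\psi(0)=0$ and $\psi'(0)\ne0$. By \eqref{sametop}, the ratio $\psi(t_m')/\psi(t_m)$ is an $r$-th root of unity. Its argument tends to $0$, so it equals $1$ for large $m$. Then $t_m=t'_m$, whence $\nu_m=\nu_m'$ and $\sigma_m|_W=\sigma_m'|_W$. Now let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{base}]
Fix a pants decomposition $\PP$. Thrice-punctured sphere groups are rigid, so $Q(X',\PP)=\tw^z_\PP Q(X,\PP)$ for some $z\in\C^\PP$. Let $\eta\in\PP$ and $c=\PP\setminus\eta$. By \S\ref{sec:twist}, $z_\eta$ is determined by the restriction to $W$, so $z_\eta=0$ by Proposition \ref{restrict}. Hence $Q(X',\PP)=Q(X,\PP)$, and therefore $X'=X$. By \eqref{cusps}, $h$ fixes every maximal cusp. These are dense, so $h$ is the identity.
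\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The frontier of a bounded domain in $\C^{3g-3}$ has topological dimension $6g-7$. So $X$ and $X'$ have the same genus, and we may regard both as points of $\T$. Given $h$, let $f$ be the extended mapping class of Theorem \ref{strata}. Then $f^{-1}\circ h\colon\partial_X\to\partial_{f^{-1}X'}$ satisfies the hypothesis of Theorem \ref{base}. Hence $X'=fX$, and $h$ is induced by the isometry in the class $f$. Uniqueness follows from that of $f$, since homotopic isometries coincide.
\end{proof}

\begin{proof}[Proof of Corollary \ref{maincor}]
An isometry induces a homeomorphism of the compactifications. So, by Theorem \ref{main}, it only remains to show that (1) implies (2). By Lemma \ref{coord}, every maximal cusp is a limit of points of $\QD(\bar X)$ whose holonomy contains an elliptic element. Since maximal cusps are dense in $\partial_X$, the interior of $\oB_X$ is exactly $B_X$. The same holds for $X'$, which has the same genus by dimension. By invariance of domain, a homeomorphism $\oB_X\to\oB_{X'}$ carries $\partial_X$ onto $\partial_{X'}$.
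\end{proof}

\begin{thebibliography}{BBCM}

\bibitem[Ab]{Ab} W. Abikoff, \emph{Degenerating families of Riemann surfaces}, Ann. of Math. 105 (1977).

\bibitem[AL]{AL} J. W. Anderson and C. Lecuire, \emph{Strong convergence of Kleinian groups: the cracked eggshell}, Comment. Math. Helv. 88 (2013).

\bibitem[Be]{Be} L. Bers, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups I}, Ann. of Math. 91 (1970).

\bibitem[Bo]{Bo} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986).

\bibitem[Br1]{Br1} J. Brock, \emph{Continuity of Thurston's length function}, Geom. Funct. Anal. 10 (2000).

\bibitem[Br2]{Br2} J. Brock, \emph{Iteration of mapping classes and limits of hyperbolic 3-manifolds}, Invent. Math. 143 (2001).

\bibitem[Br3]{Br3} J. Brock, \emph{The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

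\bibitem[BB]{BB} J. Brock and K. Bromberg, \emph{Geometric inflexibility and 3-manifolds that fiber over the circle}, J. Topol. 4 (2011).

\bibitem[BBCM]{BBCM} J. Brock, K. Bromberg, R. Canary and Y. Minsky, \emph{Local topology in deformation spaces of hyperbolic 3-manifolds}, Geom. Topol. 15 (2011).

\bibitem[BCM]{BCM} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups II: the ending lamination conjecture}, Ann. of Math. 176 (2012).

\bibitem[Bm]{Bm} K. Bromberg, \emph{The space of Kleinian punctured torus groups is not locally connected}, Duke Math. J. 156 (2011).

\bibitem[Ca]{Ca} R. Canary, \emph{Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993).

\bibitem[DK]{DK} D. Dumas and A. Kent, \emph{Slicing, skinning, and grafting}, Amer. J. Math. 131 (2009).

\bibitem[En]{En} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.

\bibitem[FPS]{FPS} D. Futer, J. Purcell and S. Schleimer, \emph{Effective drilling and filling of tame hyperbolic 3-manifolds}, Comment. Math. Helv. 97 (2022).

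\bibitem[Ga]{Ga} D. Gabai, \emph{Almost filling laminations and the connectivity of ending lamination space}, Geom. Topol. 13 (2009).

\bibitem[Go]{Go} D. Goodman, \emph{Spirals in the boundary of slices of quasi-Fuchsian space}, Conform. Geom. Dyn. 10 (2006).

\bibitem[He]{He} D. Hejhal, \emph{Monodromy groups and linearly polymorphic functions}, Acta Math. 135 (1975).

\bibitem[Iv]{Iv} N. Ivanov, \emph{Automorphisms of complexes of curves and of Teichm\"uller spaces}, Internat. Math. Res. Notices (1997), no. 14.

\bibitem[KT]{KT} S. Kerckhoff and W. Thurston, \emph{Non-continuity of the action of the modular group at Bers' boundary of Teichm\"uller space}, Invent. Math. 100 (1990).

\bibitem[Kl]{Kl} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. 16 (2022).

\bibitem[Kr]{Kr} I. Kra, \emph{A generalization of a theorem of Poincar\'e}, Proc. Amer. Math. Soc. 27 (1971).

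\bibitem[LS]{LS} C. Leininger and S. Schleimer, \emph{Connectivity of the space of ending laminations}, Duke Math. J. 150 (2009).

\bibitem[Lu]{Lu} F. Luo, \emph{Monodromy groups of projective structures on punctured surfaces}, Invent. Math. 111 (1993).

\bibitem[Mag]{Mag} A. Magid, \emph{Deformation spaces of Kleinian surface groups are not locally connected}, Geom. Topol. 16 (2012).

\bibitem[Mar]{Mar} A. Marden, \emph{The geometry of finitely generated Kleinian groups}, Ann. of Math. 99 (1974).

\bibitem[Ma1]{Ma1} B. Maskit, \emph{On boundaries of Teichm\"uller spaces and on Kleinian groups II}, Ann. of Math. 91 (1970).

\bibitem[Ma2]{Ma2} B. Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem[Ms]{Ms} H. Masur, \emph{The extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).

\bibitem[MM]{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999).

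\bibitem[Mc]{Mc} C. McMullen, \emph{Cusps are dense}, Ann. of Math. 133 (1991).

\bibitem[Mi1]{Mi1} Y. Minsky, \emph{The classification of punctured-torus groups}, Ann. of Math. 149 (1999).

\bibitem[Mi2]{Mi2} Y. Minsky, \emph{Bounded geometry for Kleinian groups}, Invent. Math. 146 (2001).

\bibitem[Mj]{Mj} M. Mj, \emph{Ending laminations and Cannon-Thurston maps}, Geom. Funct. Anal. 24 (2014).

\bibitem[MO]{MO} M. Mj and K. Ohshika, \emph{Discontinuous motions of limit sets}, arXiv:1704.00269.

\bibitem[MS1]{MS1} M. Mj and C. Series, \emph{Limits of limit sets I}, Geom. Dedicata 167 (2013).

\bibitem[MS2]{MS2} M. Mj and C. Series, \emph{Limits of limit sets II: geometrically infinite groups}, Geom. Topol. 21 (2017).

\bibitem[Oh1]{Oh1} K. Ohshika, \emph{Geometrically finite Kleinian groups and parabolic elements}, Proc. Edinburgh Math. Soc. 41 (1998).

\bibitem[Oh2]{Oh2} K. Ohshika, \emph{Reduced Bers boundaries of Teichm\"uller spaces}, Ann. Inst. Fourier 64 (2014).

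\bibitem[RS]{RS} K. Rafi and S. Schleimer, \emph{Curve complexes are rigid}, Duke Math. J. 158 (2011).

\bibitem[Sh]{Sh} H. Shiga, \emph{On analytic and geometric properties of Teichm\"uller spaces}, J. Math. Kyoto Univ. 24 (1984).

\bibitem[Su1]{Su1} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, in Riemann surfaces and related topics, Ann. of Math. Stud. 97, Princeton, 1981.

\bibitem[Su2]{Su2} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II}, Acta Math. 155 (1985).

\end{thebibliography}

\end{document}
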